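\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{subsection}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\cod}{cod}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Arbitrary systems of cubic forms in almost linearly many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
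We show that any $R$ forms of degree at most three over a totally imaginary number field $K$ have a common nontrivial zero over $K$, once the number of variables exceeds $C_KR(\log 2R)^{20}$. No nonsingularity, genericity or local solubility is assumed. The bound is best possible apart from the constant and the logarithm, and it replaces one of order $R^4$. Over $\Q$ we prove existence and weak approximation for zeros of cubic systems under a rank condition which allows individual forms to have polylogarithmic rank.
\end{abstract}

\section{Introduction}

\subsection{Results}

Let $F$ be a system of $R$ forms of positive degree in $n$ variables, and let $V(F)$ be the affine variety $F(x)=0$. We ask how large $n$ must be to force a nontrivial zero when nothing further is known about $F$. The following answer is proved at the end of \S\ref{sec:reg}.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $K$ be a totally imaginary number field of degree $D$, and let $F$ consist of $R$ forms over $K$ of degree at most $3$. If
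\begin{equation}\label{eq:main}
n\geq CD^2R(\log 2DR)^{20},
\end{equation}
then $F$ has a nontrivial zero in $K^n$. For every $n$, the codimension of the Zariski closure of the zeros in $K^n$ is at most the right-hand side of \eqref{eq:main}.
\end{theorem}

Clearly $n>R$ is necessary. Artin's conjecture, in its form for systems, predicts a bound linear in $R$. Peck~\cite{Peck} proved that some bound exists in every degree, and Wooley's quantitative version~\cite{Woo} requires $n\gg R^4$ for cubic forms. For rational cubic forms Schmidt~\cite{Sch} obtained $(10R)^5$, which Dietmann~\cite{D17} reduced to $O(R^4)$. Lampert, Snowden and Ziegler~\cite{LSZ} bound the codimension of the zeros by an unspecified power of $R$, in every degree. Even over $\Q_p$, the best bound we know of in the literature is of order $R^2$, for $p\geq5$; see Dietmann~\cite{D26}.

Rydin Myerson~\cite{RM1,RM2,RM3} proved versions of Birch's Hasse principle~\cite{Bir} with $n$ linear in $R$. They apply to smooth complete intersections in degrees $2$ and $3$, and to systems in general position in higher degree. They take nonsingular local zeros as a hypothesis. To prove Theorem~\ref{thm:main} we must allow very singular systems and must also construct the local zeros. Over $\Q$ the method gives the following.

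\begin{theorem}\label{thm:Q}
There is an absolute constant $C$ with the following property. Let $F$ consist of $R$ linearly independent cubic forms over $\Q$. Suppose that, for each $s\geq1$, no $s$-dimensional subspace of their rational span lies in an ideal generated by fewer than $Cs(\log 2n)^{10}$ rational linear and quadratic forms.

Then $V(F)$ is geometrically irreducible, its rational points are Zariski dense, and the smooth locus of its projectivisation satisfies weak approximation. The number of integer zeros with $|x|\leq P$ is $\asymp_FP^{n-3R}$ for $P\geq1$.
\end{theorem}

For a smooth complete intersection, each nonzero form in the span has a singular locus of affine dimension less than $R$, and so needs at least $(n-R)/2$ generators. Thus every smooth intersection of $R$ cubics over $\Q$ has a rational point once $n\gg R(\log 2R)^{10}$.

We do not treat degrees above $3$. Nor do we treat arbitrary cubic systems over fields with a real place, because the auxiliary quadratic forms introduced below could be definite. We have not tried to optimise the powers of the logarithm.

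\subsection{The regularity condition}\label{sec:reg}

From now on $F=(F_2,F_3)$, where $F_j$ is a vector of $R_j$ forms of degree $j$ with span $W_j$. We put $R=R_2+R_3$ and
\[L=3+\log n.\]

\begin{definition}
Work over a field $k$. For a subspace $U\subseteq W_j$, let $h(U)$ be the least $r$ such that $U$ lies in the ideal generated by $r$ forms of positive degree less than $j$, together with $W_2$ when $j=3$. For one form $f$ we write $h(f)=h(kf)$; in this case the $r$ generators may be taken linear. We call $F$ \emph{$A$-regular over $k$} if its members are linearly independent and $h(U)\geq A\dim U$ for all such $U$.
\end{definition}

For a single form, $h$ is the relative rank of Lampert and Ziegler~\cite{LZ}. The usual hypothesis asks each form to have rank at least a power of $R$, and enforcing this increases $R$ polynomially. Our condition can be enforced at the cost of a factor $O(A^2)$. Note that $h(U)\leq n$, so that $R\leq n$ if $A\geq2$.

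A zero of $F$ is \emph{nonsingular} if the Jacobian matrix has rank $R$ there. In the next three propositions the $C_i$ are absolute constants. The first is proved in \S\ref{sec:circle} by the circle method.

\begin{proposition}\label{prop:circle}
Let $F$ have integral coefficients and be $C_1L^2$-regular over $\Qb$.
\begin{enumerate}
\item[(i)] The variety $V(F)$ is geometrically irreducible of dimension $n-R$.
\item[(ii)] For $P\geq1$, the equation $F(x)=c$ has $O_F(P^{n-2R_2-3R_3})$ integer solutions with $|x|\leq P$, uniformly in $c$. The congruence $F(x)\equiv0\pmod q$ has $O_F(q^{n-R})$ solutions.
\item[(iii)] Suppose that $F$ has a nonsingular zero over every completion of $\Q$. Then the nonsingular projective zeros satisfy weak approximation, and there are $\gg_FP^{n-2R_2-3R_3}$ integer zeros with $|x|\leq P$.
\end{enumerate}
\end{proposition}

The second, proved in \S\ref{sec:local}, disposes of the finite places.

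\begin{proposition}\label{prop:local}
If $F$ has integral coefficients and is $C_2L^8$-regular over $\Qb$, then it has a nonsingular zero over $\Q_p$ for every prime $p$.
\end{proposition}

The third, proved in \S\ref{sec:descent}, allows regularity to be checked over the ground field.

\begin{proposition}\label{prop:descent}
Let $A\geq1$. If $F$ is $C_3AL^2$-regular over a number field, then it is $A$-regular over $\Qb$.
\end{proposition}

We also need a simple way to recognise regular systems.

\begin{lemma}\label{lem:subst}
Suppose we have $m$ linear substitutions, each carrying the forms of a system $F'$ into the span of some $A$-regular system. If no nontrivial linear combination of the members of $F'$ is killed by all of them, then $F'$ is $(A/m)$-regular.
\end{lemma}

\begin{proof}
Any $U$ has an image of dimension at least $(\dim U)/m$, and substitution cannot increase $h$.
\end{proof}

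\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $A=C'D(3+\log Dn)^{10}$ with $C'$ a large absolute constant. If $C$ is large then \eqref{eq:main} gives $n\geq8A^2R$. Give a form of degree $j$ the weight $(2A)^{j-1}$. Among finite sets of forms over $K$ of degree $1$, $2$ or $3$ whose ideal contains the given forms, choose one of least total weight. It has at most $4A^2R\leq n/2$ members.

Restrict its nonlinear members to the common kernel of the linear ones, and call the result $F'$. It suffices to find a nontrivial zero of $F'$, which we may assume is nonempty. The system $F'$ is $A$-regular over $K$. Otherwise we could delete a generator, or replace $s$ generators by fewer than $As$ of lower degree, and so reduce the weight.

Let $F''$ be the restriction of scalars of $F'$ to $\Q$. Over $\Qb$ it is equivalent to the $D$ conjugates of $F'$ in disjoint sets of variables. By Proposition~\ref{prop:descent} and Lemma~\ref{lem:subst}, both Propositions~\ref{prop:circle} and~\ref{prop:local} apply to $F''$. In particular $F''$ has nonsingular zeros over every $\Q_p$. Hence each conjugate of $F'$ has a nonsingular complex zero. Since $K\otimes\R$ is a product of copies of $\mathbb C$, it follows that $F''$ has a nonsingular real zero. Proposition~\ref{prop:circle}(iii) now gives a nontrivial zero of $F'$ over $K$.

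For the last assertion, the closure in question is a cone. By the first part it meets nontrivially every $K$-subspace whose dimension satisfies \eqref{eq:main}, and this bounds its codimension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Q}]
By the three propositions, $V(F)$ is geometrically irreducible of codimension $R$ and has nonsingular points over every $\Q_p$. A general real linear space of complementary dimension therefore meets its projectivisation in $3^R$ nonsingular points. One of these is real. Now apply Proposition~\ref{prop:circle}(ii) and (iii). Zariski density follows from approximation at the real place.
\end{proof}

\section{Counting forms of small rank}\label{sec:count}

In this section we show that a regular system contains very few forms of small rank, and we bound complete exponential sums in terms of that rank. We work modulo arbitrary powers of a prime $p$. The constants do not depend on $p$, on the modulus, or on $n$.

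\subsection{Forms on lattices}

A \emph{lattice} is a free $\Z_p$-module $V$ of rank $n$, and sublattices have finite index. For a finite abelian $p$-group $G$ put $\ell(G)=\log_p\#G$, and write $\cod V'=\ell(V/V')$. In this section a \emph{form} is a symmetric bilinear or trilinear map to $\Q_p/\Z_p$.

\begin{definition}
A \emph{pair} $(V,\cB)$ is a lattice with a finite group $\cB$ of bilinear forms on it. For a sublattice $V'$ and a homomorphism $c:V'\to\cB$, put
\[c^*(x,y,z)=c(x)(y,z)+c(y)(x,z)+c(z)(x,y).\]
A trilinear form is \emph{null on $V'$} if it equals some $c^*$ there. A bilinear form is null on $V'$ if it vanishes there. We let $h(T)$ be the least value of $\cod V'$ for which $T$ is null on $V'$. We call $T$ null if $h(T)=0$.

A \emph{refinement} is a pair $(V',\cB')$ with $V'\subseteq V$ and $\cB'\supseteq\cB|_{V'}$. Its \emph{size} is $\cod V'+\ell(\cB'/\cB|_{V'})$.

The group $\cB$ is \emph{$A$-regular} if, for each $V'$, its elements vanishing on $V'$ form a group of length at most $(\cod V')/A$. A finite group $\cT$ of trilinear forms modulo null forms is \emph{$A$-regular} if, for each refinement of size $s$, its elements which become null form a group of length at most $s/A$.
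\end{definition}

The function $h$ is subadditive, satisfies $h(mT)\leq h(T)$, and does not increase under refinement. In an $A$-regular group every nonzero element has $h\geq A$. For bilinear $B$ let $\rk B$ be the value of $\cod$ on its radical, so that $h(B)\leq\rk B\leq2h(B)$.

Let $V^+\subseteq V^-$ be sublattices and let $k\in\{2,3,4\}$. A trilinear form $T$ has \emph{order $k$ at $(V^-,V^+)$} if, for some $c:V^-\to\cB$, the form $T-c^*$ on $V^-$ vanishes whenever at least $4-k$ of its arguments lie in $V^+$. So order $4$ means null on $V^-$.

If $T=c^*$ on $V'$, we define a homomorphism $\phi$ from $V$ to bilinear forms on $V'$ by
\begin{equation}\label{eq:phi}
\phi(x)(y,z)=T(x,y,z)-c(y)(x,z)-c(z)(x,y).
\end{equation}
For $x\in V'$ we have $\phi(x)=c(x)|_{V'}$.

\begin{lemma}\label{lem:basic}
Let $A\geq2$.
\begin{enumerate}
\item[(i)] Let $\cB$ be $A$-regular, let $V'\subseteq V_0$, and let $c:V_0\to\cB$ satisfy $c^*(V_0,V',V')=0$. Then $\ell(c(V_0))\leq2(\cod V')/A$.
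\item[(ii)] In \eqref{eq:phi}, suppose that $V_1\subseteq V'$ and $\phi(V^-)|_{V_1}\subseteq\cB|_{V_1}$. Then $T$ has order $2$ at $(V^-,V^+)$ for some $V^+$ with
\[\cod V^+\leq\cod(V_1\cap V^-)+\ell(\cB)-\ell(\cB|_{V_1}).\]
\item[(iii)] To \emph{$A$-regularise} a pair $(V',\cB')$, pass to a sublattice $V''$ minimising $\cod V''+A\ell(\cB'|_{V''})$. This makes the group $A$-regular. Suppose we start from a $2A$-regular $\cB$ and make refinements of total size $s$, $A$-regularising after each. Then the final pair is a refinement of size at most $2As$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The forms in $c(V_0)$ vanish on $V'\cap\ker c$. So $l=\ell(c(V_0))$ satisfies $Al\leq\cod V'+l$.

(ii) As $V^-$ is free, there is $c':V^-\to\cB$ with $c'(x)=\phi(x)$ on $V_1$. On $V_1\cap V^-$, the map $c'-c$ takes values in forms vanishing on $V_1$. Let $V^+$ be its kernel there. For $x\in V^-$ and $y,z\in V^+$ we have $(T-c'^*)(x,y,z)=\phi(x)(y,z)-c'(x)(y,z)=0$.

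(iii) Regularity is immediate from minimality. Consider $\cod V'+A(\ell(\cB')-\ell(\cB))$. A refinement of size $s'$ increases this by at most $As'$, and regularising does not increase it. Since $\cB$ is $2A$-regular, it is at least half the size of $(V',\cB')$.
\end{proof}

\subsection{Recovering a group from a few of its elements}

The next lemma is the heart of the paper. It says that if all the forms in a group have small rank, then a bounded number of them already determine much of the reason.

\begin{lemma}\label{lem:halve}
There are absolute constants $A_0,t_0$ with the following property. Let $\cB$ be $A_0$-regular and let $\rho>0$. To each $t_0$-tuple of forms, taken modulo null forms, one can attach a refinement of size at most $t_0\rho$, such that the following holds. If $U$ is any finite group of forms modulo null forms with $h\leq\rho$ on $U$, then some tuple from $U$ gives a refinement in which $h\leq\rho/2$ on $U$.
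\end{lemma}

\begin{proof}
Fix a representative of each class, with $0$ representing the zero class. We build the refinement in stages, each prescribed by a bounded number of elements of $U$. All auxiliary data attached to a form are chosen as functions of that form, of $\rho$, and of the earlier stages. The zero form receives trivial data and can be used as padding. To tuples for which the construction is undefined we attach the trivial refinement.

On passing to a sublattice we intersect all other lattices with it, and measure $\cod$ inside it. This does not increase any value of $\cod$. Below, $T_1,T_2,\dotsc$ are independent uniform random elements of $U$. We treat trilinear forms first.

\emph{Making sublattices independent.} The \emph{defect} of $V_1,\dotsc,V_t$ is $\Delta=\sum\cod V_i-\cod\bigcap V_i$. For a sublattice $\Lambda$ put $\Lambda_i=\Lambda\cap\bigcap_{l>i}V_l$. We have $\cod(V_i+\Lambda_i)=\cod V_i+\cod\Lambda_i-\cod\Lambda_{i-1}$, so
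\begin{equation}\label{eq:telescope}
\sum_{i=1}^t\cod(V_i+\Lambda_i)\leq\cod\Lambda+\Delta.
\end{equation}
Suppose each $T\in U$ carries a sublattice $V_T$ with $\cod V_T\leq C\rho$, where $C$ is an integer. Let $a_i$ be the expected value of $\cod\bigcap_{l\leq i}V_{T_l}-\cod\bigcap_{l<i}V_{T_l}$. This is a nonincreasing sequence in $[0,C\rho]$. After we pass to the intersection of $m$ random $V_T$, the expected defect of $t$ further ones is at most $t(a_{m+1}-a_{m+t+1})$. This is at most $\rho$ for some $m\leq Ct^2$. So by passing to the intersection of at most $Ct^2$ of the $V_T$ we can arrange that $\E\Delta\leq\rho$. We call this \emph{stabilising}.

\emph{Step 1: reaching order $2$.} Let $t$ be a constant. For each $T$ write $T=c_T^*$ on $V_T$, with $\cod V_T\leq\rho$, and define $\phi_T$ by \eqref{eq:phi}. Stabilise the $V_T$, and abbreviate the data for $T_i$ to $V_i,c_i,\phi_i$. The sum $S=T_1+\dotsb+T_t$ has $h(S)\leq\rho$, so it has data $V_S,c_S,\phi_S$ of the same kind.

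On $V_S\cap\bigcap V_i$ the map $c=\sum c_i-c_S$ satisfies $c^*=0$. By Lemma~\ref{lem:basic}(i), applied in the original lattice, its kernel $V''$ has $\cod V''=O_t(\rho)$. For $x\in V_S$ we have, as forms on $V''$,
\begin{equation}\label{eq:relation}
\phi_1(x)+\dotsb+\phi_t(x)=\phi_S(x)\in\cB|_{V''}.
\end{equation}
Apply \eqref{eq:telescope} with $\Lambda=V_S$. There are an index $i$ and values of $T_1,\dotsc,T_{i-1}$ for which the conditional expectation of $\cod(V_i+\Lambda_i)$ is at most $2\rho/t$. Refine by passing to $\bigcap_{l<i}V_l$ and adjoining the groups $\phi_l(V)$, $l<i$, to $\cB$. Since $\phi_l(V_l)\subseteq\cB|_{V_l}$, this has size at most $2t\rho$.

By \eqref{eq:relation}, for $x\in V_i+\Lambda_i$ the form $\phi_i(x)$ agrees on $V''$ with a member of the enlarged group. The members of that group vanishing on $V''$ have length $O_t(\rho)$. So Lemma~\ref{lem:basic}(ii) applies to $T_i$, which is still uniform on $U$. We conclude that each $T\in U$ has order $2$ at some $(V_T^-,V_T^+)$, where
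\[\cod V_T^+=O_t(\rho),\qquad\E\cod V_T^-\leq2\rho/t.\]
Here and below we make this choice independent of $U$ by minimising $\cod V_T^-$ subject to the stated bound on $\cod V_T^+$. Finally we $(A_0/2)$-regularise, using Lemma~\ref{lem:basic}(iii).

\emph{Step 2: raising the order.} Let $k\in\{2,3\}$, let $m$ be a constant, and now put $t=k(m-1)+1$. Suppose that each $T\in U$ has order $k$, with $\cod V_T^+=O(\rho)$ and $\E\cod V_T^-\leq\rho/t$. We shall obtain order $k+1$, with
\begin{equation}\label{eq:raise}
\cod V_T^+=O(\rho),\qquad\E\cod V_T^-\leq4k\rho/m.
\end{equation}
The implied constants in this step do not depend on $A_0$.

Stabilise the $V_T^+$. Let $Y_i=T_i-c_i^*$ be the form on $V_i^-$ exhibiting the order of $T_i$, and define $S,V_S$ as before. On $V_S\cap\bigcap V_i^-$ we have $\sum Y_i=c^*$ for some $c$. This form vanishes when two arguments lie in $\bigcap V_i^+$. Apply Lemma~\ref{lem:basic}(i) in the lattice reached at the end of Step~1. The image of $c$ has length $O(\rho/A_0)$, which is at most $\rho$ if $A_0$ is large. So $\Lambda=\ker c$ satisfies
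\[Y_1+\dotsb+Y_t=0\ \text{ on }\Lambda,\qquad\E\cod\Lambda\leq3\rho.\]

The lattice $\Lambda$ is a symmetric function of the $T_i$. Hence in \eqref{eq:telescope}, applied to the $V_i^+$, the expectations of the summands are nonincreasing in $i$. The $m$th is therefore at most $4\rho/m$. Split $\{2,\dotsc,t\}$ into sets $I_1,\dotsc,I_k$ of size $m-1$, and put
\[
\Lambda^{(a)}=\Lambda\cap\!\!\bigcap_{l\notin I_a\cup\{1\}}\!\!V_l^+,\qquad
V^\flat=\bigcap_{a=1}^k(\Lambda^{(a)}+V_1^+),\qquad
V^\sharp=\Lambda\cap\bigcap_{l=1}^tV_l^+.
\]
Then $V^\sharp\subseteq V^\flat\subseteq V_1^-$, and by symmetry $\E\cod V^\flat\leq4k\rho/m$.

Take $x_a\in\Lambda^{(a)}$ for $a\leq k$, and take $x_3\in V^\sharp$ if $k=2$. For each $l\neq1$, at most one of $x_1,x_2,x_3$ lies outside $V_l^+$, so $Y_l(x_1,x_2,x_3)=0$. Hence $Y_1(x_1,x_2,x_3)=0$. Since $T_1$ has order $k$, this value is unchanged when elements of $V_1^+$ are added to $x_1,\dotsc,x_k$. So $T_1$ has order $k+1$ at $(V^\flat,V^\sharp)$, which gives \eqref{eq:raise}.

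\emph{Conclusion.} Perform Step~1, then Step~2 with $k=2$, then Step~2 with $k=3$. Choose their constants in reverse order, starting from $m=48$ for $k=3$. Choose $A_0$ after these, and $t_0$ last. We reach order $4$, and so $\E h(T)\leq\rho/4$. Averaging $h(T)\leq h(T+T')+h(T')$ over $T'\in U$ gives $h\leq\rho/2$ on $U$.

For bilinear forms a single application of Step~2 suffices. Let $V_T^+$ be the radical of $T$, let $\Lambda=V_S$, and use two sets $I_a$. The same argument shows that $T_1$ vanishes on $V^\flat$.
\end{proof}

Iterating with $\cB=0$ shows that
\begin{equation}\label{eq:common}
\parbox{0.8\textwidth}{a finite group of bilinear forms, all of rank at most $\rho$, vanishes on a sublattice $V'$ with $\cod V'=O(\rho)$.}
\end{equation}

\begin{lemma}\label{lem:count}
Let $\epsilon>0$. Suppose that $\cB$ is $C(\epsilon)L^2$-regular. Then for every $r\geq0$ it has at most $p^{\epsilon r}$ elements with $h\leq r$. The same holds for $\cT$, if $\cT$ is also $C(\epsilon)L^2$-regular.
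\end{lemma}

\begin{proof}
Put $A=C(\epsilon)L^2$, and let $G_0$ be the group in question. It can be generated by $n^3$ elements. If $h(T)\leq a\in\Z$, then $T$ is null on $p^aV$, and so $p^{3a}T$ is null.

Given $\rho$, apply Lemma~\ref{lem:halve} with $\rho,\rho/2,\dotsc$, $A_0$-regularising each time, until the bound for $h$ is some $\rho'\leq\rho/(An^3)$. This uses $J=O(\log nA)$ elements and gives a refinement of size $O(\rho)$. Define the \emph{container} of this $J$-tuple to be the group of $T\in G_0$ for which $p^{3\lfloor\rho'\rfloor}T$ is null in the refinement. By regularity its length is at most $C_0\rho/A$, with $C_0$ absolute. Every subgroup on which $h\leq\rho$ lies in the container of a $J$-tuple of its own elements.

We may suppose that $r\geq1$. Let $\cA$ be a set of elements with $h\leq r$, lying in a subgroup of length at most $m$, where $m\geq2C_0r/A$. Put $N=\lfloor Am/(2C_0r)\rfloor$ and $\rho=Nr$. Any $N$ elements of $\cA$ generate a group on which $h\leq\rho$. So they all lie in one of at most $p^{Jm}$ containers, each of length at most $m/2$. Counting $N$-tuples, we see that one container holds at least
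\[p^{-Jm/N}\#\cA\geq p^{-4C_0Jr/A}\#\cA\]
elements of $\cA$.

Start from the set of all elements with $h\leq r$, for which we can take $m=3rn^3$. After $O(\log nA)$ halvings we have $m<2C_0r/A$. So the original set has at most $p^{O(r(\log nA)^2/A)}$ elements, which suffices.
\end{proof}

\subsection{Complete exponential sums}

A \emph{phase of degree at most $j$} is a continuous map $f:V\to\Q_p/\Z_p$ killed by $j+1$ differencing operations. Its $j$th difference $d^jf$ is a form. We write $e(t)=e^{2\pi it}$. Squaring gives $|\E e(Q)|\leq p^{-\rk(d^2Q)/2}$ for a quadratic phase $Q$. For a cubic phase $f$ with $d^3f=Y$, three differencing steps give
\begin{equation}\label{eq:bias}
|\E e(f)|^8\leq b(Y),\qquad\text{where }b(Y)=\E_xp^{-\rk Y(x,\cdot,\cdot)}.
\end{equation}

The next lemma adapts the choice of base point in Lampert's proof~\cite{Lam} that slice rank is bounded linearly by analytic rank; see also~\cite{AKZ}.

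\begin{lemma}\label{lem:inverse}
Let $\psi$ be a homomorphism from a finite abelian group $G$ to bilinear forms, and put $Z(\theta)=\sum_gp^{-\theta\rk\psi(g)}$. Suppose that $Z(1/2)\leq p^rZ(1)$ with $r>0$. Then there is a subgroup $G'$ with $\#G'\geq Z(1)/3$ such that $\psi(G')$ vanishes on some $V_1$ with $\cod V_1=O(r)$.
\end{lemma}

\begin{proof}
Choose $(g,y)$ uniformly subject to $\psi(g)(y,\cdot)=0$. Then $\E p^{\rk\psi(g)/2}\leq p^r$, so $\E\rk\psi(g)\leq2r$. Given $y$, the element $g$ is uniform in a subgroup $G_y$, and $\E(1/\#G_y)=1/Z(1)$. By Markov's inequality some $G_y$ has at least $Z(1)/3$ elements and average rank at most $6r$. By subadditivity all its ranks are at most $12r$. Now use \eqref{eq:common}.
\end{proof}

\begin{lemma}\label{lem:weyl}
There are absolute constants $C$ and $\eta\in(0,1/16]$ with the following property. Let $\cB$ be $CL^2$-regular, and let $\cP$ be a group of quadratic phases which $d^2$ maps isomorphically onto $\cB$. Put $\nu=\sum_{Q\in\cP}e(Q)$. If $f$ is a cubic phase and $\rho=h(d^3f)\geq C$, then
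\[|\E\,\nu\,e(f)|\leq p^{-\eta\rho}.\]
\end{lemma}

\begin{proof}
Put $r=\eta\rho$ and suppose that the bound fails. We take $C$ large in terms of $\eta$, so that $r\geq1$ and Lemma~\ref{lem:count} holds with $\epsilon=\eta$. Implied constants do not depend on $\eta$.

Let $\cod V''=O(\rho)$ and let $B_0$ be any bilinear form on $V''$. Two elements $B\in\cB$ with $\rk(B_0+B|_{V''})\leq a$ differ by an element with $h\leq2a+\cod V''$. Hence
\begin{equation}\label{eq:coset}
\sum_{B\in\cB}p^{-\rk(B_0+B|_{V''})/4}\leq p^{O(r)}.
\end{equation}

Write $T=d^3f=c^*$ on $V'$, where $\cod V'=\rho$. Write $c=\sum\lambda_id^2Q_i$, with $\lambda_i$ coordinates on $V'$ and $Q_i\in\cP$. As $\cP$ vanishes on the support of $\nu$, on a coset $x+V'$ we may replace $f(x+y)$ by
\begin{equation}\label{eq:modify}
f(x+y)-\sum\lambda_i(y)Q_i(x+y).
\end{equation}
This is quadratic in $y\in V'$. Its second difference is $B_0+\phi(x)$, with $\phi$ as in \eqref{eq:phi} and $B_0$ independent of $x$. Therefore
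\[p^{-r}<\E_x\sum_{B\in\cB}p^{-\rk(B_0+\phi(x)+B|_{V'})/2}.\]
By \eqref{eq:coset}, for a proportion $p^{-O(r)}$ of $x$ some $B$ makes this rank $O(r)$. On subtracting one such $x$, the same holds with $B_0$ omitted.

Apply Lemma~\ref{lem:inverse} to $\psi(x,B)=\phi(x)+B|_{V'}$ on $(V/p^NV)\times\cB$, with $N$ large. We have just shown that $Z(1)\geq p^{Nn-O(r)}$, while $Z(1/2)\leq p^{Nn+O(r)}$ by \eqref{eq:coset}. We obtain $G'$ and $V_1\subseteq V'$, with $\cod V_1\leq\rho+O(r)$. By regularity $\ell(G'\cap\cB)=O(r)$. So the projection of $G'$ to $V/p^NV$ defines a sublattice $V^-$ with $\cod V^-=O(r)$. By Lemma~\ref{lem:basic}(ii), $T$ has order $2$ at $(V^-,V^+)$, where $\cod V^+=O(\rho)$. Let $Y=T-c'^*$ exhibit this order.

Pass to a coset of $V^-$ on which $|\E\nu e(f)|>p^{-r}$, and modify $f$ as in \eqref{eq:modify} using $c'$. We obtain a phase $f'$ with $d^3f'=Y$. On every coset of $V^+$ it is quadratic, with the same second difference $B_1$. So, with $b(Y)$ taken on $V^-$, we have
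\[p^{-r}<\sum_{B\in\cB}\min\bigl\{b(Y)^{1/8},\,p^{-\rk(B_1+B|_{V^+})/2}\bigr\}\leq b(Y)^{1/16}p^{O(r)},\]
by \eqref{eq:bias} and \eqref{eq:coset}. Thus $b(Y)\geq p^{-O(r)}$. Lemma~\ref{lem:inverse}, applied to $x\mapsto Y(x,\cdot,\cdot)$, shows that $Y$ vanishes on a sublattice with $\cod=O(r)$. Hence $\rho=O(\eta\rho)$, which is false for small $\eta$.
\end{proof}

\section{Proof of Proposition~\ref{prop:circle}}\label{sec:circle}

In this section $F$ is integral and is $A$-regular over $\Qb$. Constants in the notations $\ll$ and $O(\cdot)$ may depend on $F$. Constants written $C$ or $C(\cdot)$ do not.

\subsection{Sums modulo a prime}

We start with a tangent space argument of a familiar kind; compare~\cite{KLP}.

\begin{lemma}\label{lem:tangent}
Let $k$ have characteristic zero. Let $\Sigma\subseteq W_j$ be a set of forms over $k$, each with $h\leq r$ over $k$, whose Zariski closure has dimension $s$. Then some $s$-dimensional $k$-subspace $U\subseteq W_j$ has $h(U)\leq2r$ over $k$.
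\end{lemma}

\begin{proof}
For each $f\in\Sigma$ choose a presentation $f=f_0+\sum_{i\leq r}\lambda_ig_i$, with $\lambda_i$ linear and $f_0$ in the ideal of the lower degree forms of $F$. Some component of the Zariski closure of the set of presentations has an image of dimension $s$ in $W_j$. Its $k$-points are dense, and at a general one the differential has rank $s$. The image of that differential lies in the ideal generated by the $\lambda_i$, the $g_i$ and the lower degree forms.
\end{proof}

For $\beta\in(p^{-1}\Z/\Z)^{R_j}$ put
\[S_2^p(\beta)=\E_{x\bmod p}\,e(\beta\cdot F_2(x)),\qquad
S_3^p(\beta)=\E_{x\bmod p}\,p^{R_2}1_{p\mid F_2(x)}e(\beta\cdot F_3(x)).\]

\begin{lemma}\label{lem:modp}
If $0<\theta\leq1$ and $A\geq C\max\{L^2,1/\theta\}$, then $\sum_{\beta\neq0}|S_j^p(\beta)|^\theta\ll p^{-1}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tangent}, the constructible set $\{f\in W_j:h(f)\leq r\}$ has dimension at most $2r/A$. For large $p$ this remains true over $\overline\F_p$, as does $A$-regularity. So the set has $O(p^{2r/A})$ points over $\F_p$, and it has no nonzero point if $r<A$.

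Every sublattice $V'\subseteq\Z_p^n$ contains a direct summand of $\Z_p^n$ of corank at most $\cod V'$. So the second differences of the phases $\beta\cdot F_2$ form an $A$-regular group. For the same reason, the invariant $h$ of \S\ref{sec:count} is at least the invariant $h$ over $\overline\F_p$. By Lemma~\ref{lem:weyl} and the bound for quadratic sums, our sum is $\ll\sum_{A\leq r\leq n}p^{2r/A-\theta\eta r}\ll p^{-1}$.
\end{proof}

Taking $\theta=1$ shows that $F$ has $(1+O(1/p))p^{n-R}$ zeros modulo $p$. Every component of $V(F)$ has dimension at least $n-R$. Part (i) of the proposition follows from the Lang--Weil estimate, at primes which split completely in a field of definition of the components.

\subsection{Multilinear sums}

Put $w(z)=e^{-\pi|z|^2}$, and let $T_j=d^jF_j$ be the vector of multilinear forms attached to $F_j$. Let $G$ be a graph, each vertex $v$ of which carries a variable $z_v\in\Z^n$ and a scale $P_v\geq2$. We write $\E_{z_v}$ for $P_v^{-n}\sum_{z_v}w(z_v/P_v)$, and put $P_\tau=\prod_{v\in\tau}P_v$. For an edge $\tau$ set $\nu_\tau=P_\tau^{R_2}1_{T_2(z_\tau)=0}$, and let $\nu_G$ be the product over all edges. If $\sigma$ is a set of $j\in\{2,3\}$ vertices which is not an edge, define
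\[\Phi_{G,\sigma}(\alpha)=\E\,\nu_G\,e(\alpha\cdot T_j(z_\sigma)),\qquad\alpha\in(\R/\Z)^{R_j}.\]
The Haar measure $d\alpha$ is normalised to have total mass $P_\sigma^{R_j}$. With the same convention, $\nu_\tau=\int e(\gamma\cdot T_2(z_\tau))\,d\gamma$.

We write $\E^p$, $\nu^p_\tau=p^{R_2}1_{p\mid T_2(z_\tau)}$ and $\Phi^p$ for the analogues with uniform variables modulo $p$.

For a subgroup $\Lambda\subseteq\Z^n$ and $a,\xi\in\R^n$, Poisson summation gives
\begin{equation}\label{eq:poisson}
\Bigl|\sum_{z\in\Lambda}w\bigl((z+a)/P\bigr)e(\xi\cdot z)\Bigr|\leq\sum_{z\in\Lambda}w(z/P)e(\xi\cdot z).
\end{equation}
In particular $\Phi_{G,\sigma}\geq0$. Suppose that in some average the phase and the equations involving $z_v$ are affine in $z_v$. By \eqref{eq:poisson}, we get an upper bound by replacing them with their linear parts and centring the Gaussian. We call this \emph{linearising in $z_v$}. The finite field version of this positivity is used by Lovett~\cite{Lov}.

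The next lemma is a form of Rydin Myerson's principle~\cite{RM1} that two large values of a sum constrain the difference of their frequencies.

\begin{lemma}\label{lem:product}
Suppose that every edge of $G$ meets $\sigma$. Fix the variables outside $\sigma$ and a real multilinear form $\psi(z_\sigma)$, and put $\Psi(\alpha)=\E_{z_\sigma}\nu_Ge(\alpha\cdot T_j(z_\sigma)+\psi)$. Then
\[\Psi(\alpha)\Psi(\alpha')\ll\E_{z_\sigma,y_\sigma}\nu_{G'}\,e\bigl((\alpha-\alpha')\cdot T_j(z_\sigma)\bigr).\]
Here, for $v\in\sigma$, the variable $z_v$ has scale $P_v/\sqrt2$ and $y_v$ is a new vertex of scale $\sqrt2P_v$. The graph $G'$ contains each edge of $G$, together with a copy in which one endpoint $z_v$, $v\in\sigma$, is replaced by $y_v$.
\end{lemma}

\begin{proof}
Write the variables of $\Psi(\alpha)$ as $z_v+y_v$, and those of $\overline{\Psi(\alpha')}$ as $z_v$. Use the identity $w(z)w(z+y)=w(\sqrt2(z+y/2))w(y/\sqrt2)$. For each edge, replace the equation in $z+y$ by its difference with the equation in $z$. Now linearise in each $z_v$, $v\in\sigma$, in turn.
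\end{proof}

\begin{lemma}\label{lem:mean}
Let $0<\epsilon\leq1$, $\kappa\geq2$ and $A\geq C(\epsilon,\kappa)L^2$. Suppose that $G$ has at most $\kappa$ vertices and that $P_u\leq P_v^\kappa$ for all $u,v$. Then
\[\E\nu_G\ll1,\qquad\int\Phi_{G,\sigma}(\alpha)^\epsilon\,d\alpha\ll1.\]
Suppose further that $G$ has vertex set $\sigma$, that all scales are $\asymp P$, and that $\Phi_{G,\sigma}(\alpha)\geq\delta>0$. Then $\|q\alpha\|\ll_\delta P^{-j}$ for some positive integer $q\ll_\delta1$.
\end{lemma}

\begin{proof}
We may assume that the scales are large.

\emph{Reduction to vertex set $\sigma$.} Suppose that the integral bound is known for $j=2$ and graphs with no edges. For any $G$, expand each $\nu_\tau$ with $\tau\not\subseteq\sigma$ as an integral over a frequency $\gamma_\tau$. Let $G_0$ consist of the remaining edges. Linearising in the variables of $\sigma$ bounds the integrand by $\Phi_{G_0,\sigma}(\alpha)$. Linearising in those of $\tau$ bounds it by $\Phi_{G_0,\tau}(\gamma_\tau)$. Taking a weighted geometric mean, we find that
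\begin{equation}\label{eq:remove}
\Phi_{G,\sigma}(\alpha)\ll\Phi_{G_0,\sigma}(\alpha)^{1/2}.
\end{equation}
This holds first for $j=2$, where $G_0$ has no edges. That gives the integral bound for $j=2$ and all $G$, and hence \eqref{eq:remove} for $j=3$. Expanding every edge gives $\E\nu_G\ll1$. The same expansion modulo $p$, with Lemmas~\ref{lem:subst} and~\ref{lem:modp}, gives $\E^p\nu_G^p\ll1$ for graphs with at most $A/C$ edges.

So we may assume that $G$ has vertex set $\sigma$, and we drop the subscripts on $\Phi$. We run the argument below first for $j=2$, when there are no edges and all assertions about them are trivial. We then run it for $j=3$, using the case $j=2$ with other values of $\epsilon$ and $\kappa$.

\emph{Reduction modulo $p$.} Fix a vertex $a$ and a prime $p\leq\min P_v^{1/2}$. Write $\nu_G=\nu_0\nu_a$, where $\nu_a$ comes from the edges at $a$. If $g\geq0$ is a function modulo $p$ of the variables other than $z_a$, then
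\begin{equation}\label{eq:transfer}
\E\nu_0g\ll(\E^p\nu_0^pg^2)^{1/2}.
\end{equation}
This is clear if $\nu_0=1$. Otherwise $\nu_0$ comes from one edge $uv$. Let $M(z_u)=\E_{z_v}\nu_0$, and let $M'$ be the same with scale $P_v/p$. By \eqref{eq:poisson}, a residue class of $z_v$ contributes at most $p^{-n}\nu_0^pM'$ to $M$. So $\E_{z_v}\nu_0g\leq(MM'\,\E^p_{z_v}\nu^p_0g^2)^{1/2}$. Since $\E MM'\ll1$, Cauchy's inequality gives \eqref{eq:transfer}.

The weight $\nu_a$ imposes some number $m_a$ of linear equations on $z_a$. Let $m_a-s$ be their rank modulo $p$, so that $\E^p_{z_a}\nu^p_a=p^s$. Apply \eqref{eq:transfer} and the bound modulo $p$ for the graph with $2k$ copies of $a$. This gives
\begin{equation}\label{eq:moment}
\E\nu_0p^{ks}\ll1\qquad\text{for integers }0\leq k\leq A/C.
\end{equation}

\emph{Shrinking one scale.} Let $\Phi'$ denote $\Phi$ with $P_a$ replaced by $P_a/p$. The variable $z_a$ runs over a lattice $\Lambda$ of rank at most $n-m_a+s$. Split $\Lambda$ into cosets of $p\Lambda$ and use \eqref{eq:poisson}. The average over $z_a$ in $\Phi(\alpha)$ is then at most $p^s$ times the one in $\Phi'(p\alpha)$. The latter has bounded second moment with respect to $\nu_0$, by the bound for the graph with $a$ doubled. For $Y\geq1$, separating the terms with $p^s>Y$ and using \eqref{eq:moment} gives
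\begin{equation}\label{eq:shrink}
\Phi(\alpha)\leq Y\Phi'(p\alpha)+O(\max\{Y,p\}^{-k})\qquad(k\leq A/C).
\end{equation}

\emph{Frequencies with denominator $p$.} We claim that
\begin{equation}\label{eq:torsion}
\Phi(\beta)\ll\Phi^p(\beta)^{1/16}\qquad\text{if }p\beta=0.
\end{equation}
There are at most two edges $\tau$ at $a$. We replace their weights $\nu_\tau$ by $\nu^p_\tau$, one at a time. Let $\Theta_0,\Theta_1$ be the averages before and after one replacement, and let $\Theta_1(\gamma)$ have the extra factor $e(\gamma\cdot T_2(z_\tau))$. Then $\Theta_0=p^{-R_2}\int\Theta_1(\gamma)\,d\gamma$. Linearising in the vertex outside $\tau$ gives $|\Theta_1(\gamma)|\leq\Theta_1$.

Let $G_1$ consist of the edges whose weights are still exact, and let $\Lambda$ be the lattice of $z_a$ which they define. In $\Theta_1(\gamma)$ the variable $z_a$ runs over at most $p^{n-m_a+s}$ cosets of $p\Lambda$. On $p\Lambda$ the phase $\beta\cdot T_j$ is trivial. So \eqref{eq:poisson}, Cauchy's inequality and \eqref{eq:moment} give $|\Theta_1(\gamma)|\ll\Phi'_{G_1,\tau}(p\gamma)^{1/2}$. The factor $p^{-R_2}$ converts $d\gamma$ to the normalised measure at the new scale. By the case $j=2$,
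\[\Theta_0\ll\Theta_1^{1/2}\,p^{-R_2}\int\Phi'_{G_1,\tau}(p\gamma)^{1/4}\,d\gamma\ll\Theta_1^{1/2}.\]

After the replacements the summand is periodic in $z_a$. Its average is $g=\E^p_{z_a}\nu_a^pe(\beta\cdot T_j)\in\{0,p^s\}$, with an error $O(e^{-p})$. The error is negligible because $\Phi^p(\beta)\geq p^{-3n}$. Finally
\[\E^p\nu_0^pg^2\leq(\E^p\nu_0^pg)^{1/2}(\E^p\nu_0^pp^{3s})^{1/2}\ll\Phi^p(\beta)^{1/2},\]
and \eqref{eq:transfer} yields \eqref{eq:torsion}.

\emph{Large values.} Let $\delta$ be sufficiently small in terms of $F$, $\epsilon$ and $\kappa$. We show that $\cA_0=\{\Phi\geq\delta\}$ has measure at most $\delta^{-\epsilon/2}$. Since $\Phi\ll1$, this proves the integral bound.

Repeatedly divide the largest scale by a prime $p_i$ lying between the fourth root and the cube root of the smallest scale. This preserves the condition $P_u\leq P_v^\kappa$. Let $\Phi_i$ be the sum at stage $i$ and let $b_i$ be the value of $\log P_\sigma$ there, so that $\log p_i\geq b_i/(12\kappa)$. Stop when $b_i\leq\frac{\epsilon}{4R}\log(1/\delta)$. Call a step \emph{early} if $b_i\geq24\kappa\log(1/\delta)$, and \emph{late} otherwise. The number of late steps is at most an integer $N$ with $1\leq N\leq C(\epsilon,\kappa)L$.

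At an early step use \eqref{eq:shrink} with $Y=k=1$. These errors total $O(\delta^2)$. At a late step use $Y=\delta^{-1/N}$ and $k=4N$, so that the error is $O(\delta^4)$. We obtain thresholds $\delta_i\geq2^{-N-1}\delta^2\geq\delta^3$ such that multiplication by $p_i$ maps $\cA_i=\{\Phi_i\geq\delta_i\}$ into $\cA_{i+1}$.

Suppose that $\alpha,\alpha'\in\cA_i$ have the same image. By Lemma~\ref{lem:product}, \eqref{eq:remove} and \eqref{eq:torsion}, we have $\delta^6\ll\Phi^{p_i}(\alpha-\alpha')^{1/32}$, so that $\Phi^{p_i}(\alpha-\alpha')\geq\delta^{200}$. The multilinear forms occurring in $\Phi$ are $(A/4)$-regular by Lemma~\ref{lem:subst}: set the variables of an edge or of $\sigma$ equal to $x$, and the others to $0$. Apply Lemma~\ref{lem:modp} to them with $\theta=\epsilon/(1000N)$. The number of nonzero possibilities for $\alpha-\alpha'$ is $O(\delta^{-\epsilon/5N}/p_i)$.

So the map $\cA_i\to\cA_{i+1}$ is injective at early steps, and has fibres of size at most $\delta^{-\epsilon/4N}$ at late steps. It preserves our normalised measures locally. The last $\cA_i$ has measure at most $e^{Rb_i}\leq\delta^{-\epsilon/4}$, and the claim follows.

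\emph{Rational approximation.} Suppose that $\Phi(\alpha)\geq\delta$. Let $X$ be large in terms of $\delta$; we may assume that $P$ is large in terms of $X$. For primes $p\in[X,2X]$, \eqref{eq:shrink} gives $\Phi'(p\alpha)\geq\delta/2$. Let $\Phi''$ be the sum with scale $P_a/2X$ at $a$. By Poisson summation in $z_a$ we have $\Phi'\ll\Phi''$, so $\Phi''(p\alpha)\gg\delta$ for all these $p$.

The bound for $\E\nu_G$ at doubled scales shows that $\Phi''$ has Lipschitz constant $O(P^j/X)$. By the integral bound, a set of points with $\Phi''\gg\delta$ which is $XP^{-j}$-separated has $O_\delta(1)$ members, uniformly in $X$. So for large $X$ there are distinct $p,p'$ with $\|(p-p')\alpha\|\leq XP^{-j}$.
\end{proof}

\subsection{Counting the zeros}

Let $x$ have scale $P$, and for any $\xi$ and $c$ put
\[S_2(\alpha)=\E_xe(\alpha\cdot F_2+\xi\cdot x),\qquad
S_3(\alpha)=\E_xP^{2R_2}1_{F_2(x)=c}\,e(\alpha\cdot F_3+\xi\cdot x).\]
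Let $\Phi_2$ be the sum for two vertices and no edge, and let $\Phi_3$ be the sum for a triangle. For suitable scales $\asymp P$ we claim that, uniformly in $\xi$ and $c$,
\begin{equation}\label{eq:polyweyl}
|S_j(\alpha)|\ll\Phi_j(\alpha)^{1/8}.
\end{equation}
For $j=2$, one differencing step and linearisation give $|S_2|^2\ll\Phi_2\ll1$.

For $j=3$, difference once with shift $z_1$. The conditions become $F_2(x)=c$ and $F_2(x+z_1)=F_2(x)$, the second being affine in $x$. Expand the first as an integral over $\gamma$. Difference again with shift $z_2$, and linearise in $x=z_3$. This gives
\begin{gather*}
|S_3(\alpha)|^2\ll\E_{z_1}\int\Psi(z_1,\gamma)^{1/2}\,d\gamma,\\
\Psi(z_1,\gamma)=\E_{z_2,z_3}\nu_{12}\nu_{13}\,e\bigl(\alpha\cdot T_3(z_1,z_2,z_3)+\gamma\cdot T_2(z_2,z_3)\bigr).
\end{gather*}
By H\"older's inequality, the first line is $\ll(\E\int\Psi)^{1/4}(\E\int\Psi^{1/3})^{3/4}$. Here $\E\int\Psi=\Phi_3(\alpha)$. For each $z_1$, apply Lemma~\ref{lem:product} to $\gamma$ and a point maximising $\Psi(z_1,\cdot)$, and translate $\gamma$. Then H\"older's inequality in $z_1$ and Lemma~\ref{lem:mean} give $\E\int\Psi^{1/3}\ll\int\Phi_{G',\{2,3\}}^{1/6}\ll1$. This proves \eqref{eq:polyweyl}.

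Integrating \eqref{eq:polyweyl} proves the first assertion of part (ii). For the second, take $P=q$ and sum over the $O(q^{R_2+2R_3})$ relevant vectors $c\equiv0\pmod q$.

We turn to part (iii). A \emph{test function} is $\varphi(x)=\varphi_\infty(x/P)\prod_p\varphi_p(x)$, where $\varphi_\infty$ is smooth with compact support, each $\varphi_p$ is locally constant on $\Z_p^n$, and $\varphi_p=1$ for almost all $p$. Define
\[N_1(\varphi)=P^{-n}\sum_{x\in\Z^n}\varphi(x),\qquad N_j(\varphi)=P^{jR_j}N_{j-1}(\varphi\,1_{F_j=0})\quad(j=2,3).\]
We prove by induction on $j$ that
\begin{equation}\label{eq:limit}
N_j(\varphi)\to\prod_v\mu_{j,v}(\varphi_v)\qquad\text{as }P\to\infty.
\end{equation}
Here the $\mu_{j,v}$ are positive measures with $\sum_p|\mu_{j,p}(1)-1|<\infty$. Near each nonsingular zero of the equations imposed so far, $\mu_{j,v}$ is the Leray measure. For $j=1$ all this holds with Haar measures.

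We have $N_j(\varphi)=\int N_{j-1}(\varphi\,e(\alpha\cdot F_j))\,d\alpha$, where $d\alpha$ has mass $P^{jR_j}$. By Fourier inversion, $\varphi$ is a superposition of functions $w(x/P)e(\xi\cdot x)$ with bounded total mass. So the integrand is $\ll_\varphi\Phi_j(\alpha)^{1/8}$. By Lemma~\ref{lem:mean}, the set where $\Phi_j<\delta$ contributes $O_\varphi(\delta^{1/16})$ in absolute value. The rest lies in the arcs $\alpha=a+\theta P^{-j}$, where $a$ is rational with denominator $O_\delta(1)$ and $\theta=O_\delta(1)$.

For fixed $a$ and $\theta$, the function $\varphi\,e(\alpha\cdot F_j)$ is again a test function. By induction and bounded convergence, $N_j(\varphi)$ tends to the absolutely convergent expression
\[\sum_{a\in(\Q/\Z)^{R_j}}\int_{\R^{R_j}}\mu_{j-1,\infty}\bigl(\varphi_\infty e(\theta\cdot F_j)\bigr)\prod_p\mu_{j-1,p}\bigl(\varphi_pe(a_p\cdot F_j)\bigr)\,d\theta,\]
where $a_p$ is the $p$-primary part of $a$. Every $\mu_{j-1,v}$ is nonzero, by the hypothesis on local zeros. So each local sum or integral converges absolutely, and the expression factors as an absolutely convergent product.

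Call the local factors $\mu_{j,v}(\varphi_v)$. By Fourier inversion, $\mu_{j,v}(\varphi_v)$ is the value at $0$ of the continuous density of the image of $\varphi_v\mu_{j-1,v}$ under $F_j$. So $\mu_{j,v}$ is a positive measure, and it is the Leray measure near nonsingular zeros. This proves \eqref{eq:limit}.

Given nonsingular local zeros at finitely many places, scale the $p$-adic ones to be integral and take $\varphi_v\geq0$ supported near them. The limit in \eqref{eq:limit} is then positive, and part (iii) follows.\qed

\section{Proof of Proposition~\ref{prop:local}}\label{sec:local}

We show that $F$ has at least a constant times the expected number of zeros modulo $p^k$. To do this we impose auxiliary linear and quadratic congruences, chosen by an extremal principle so that \S\ref{sec:count} applies. This extends the $p$-normalisation of Davenport and Lewis~\cite{DL}.

Let $M=\lceil CL^2\rceil$ with $C$ a large absolute constant, and put $A=M/3-2$. Implied constants may depend on $F$ and $p$, but not on $k$. Let $\cF_j=(\Z/p^k\Z)^{R_j}$, and regard $a\in\cF_j$ as the phase $p^{-k}a\cdot F_j$. Consider triples $(V,\cP,\cN)$ in which:
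\begin{itemize}
\item $V$ is a sublattice of $\Z_p^n$;
\item $\cP$ is a finite group of quadratic phases on $V$ vanishing at $0$, and it contains the restrictions of $\cF_2$;
\item $\cN$ is a subgroup of $\cF_3$ whose members restrict into
\[(\cP)=\Bigl\{Q_0+\sum\lambda_iQ_i:Q_i\in\cP\Bigr\},\]
where the $\lambda_i$ are coordinates on $V$.
\end{itemize}
For such a triple put
\[g(m)=m\cod V+\tbinom m2\bigl(\ell(\cP)-kR_2\bigr)-\tbinom m3\ell(\cN).\]
Choose a triple minimising $g(M)$. Comparison with $V=\Z_p^n$, $\cN=0$ shows that $g(M)\leq0$. Put $\cB=d^2\cP$.

\emph{The quadratic phases are regular.} Suppose that a subgroup of $\cP$ of length $s$ has second differences vanishing on $V'$, where $\ell(V/V')=t$. Its members are characters of $V'$, so they vanish on a sublattice of index at most $p^s$ in $V'$. By minimality $\binom M2s\leq M(t+s)$. So $d^2$ is injective on $\cP$, and $\cB$ is $A$-regular. This used only minimality under passage to sublattices.

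\emph{The cubic phases are regular.} Let $\cN\subseteq\cN'\subseteq\cF_3$ with $\ell(\cN'/\cN)=s$. Suppose that $d^3\cN'$ becomes null in a refinement $(V',\cB')$ of size $t$.

We first enlarge $\cP|_{V'}$ to a group $\cP'$ with $d^2\cP'=\cB'$, increasing its length by only $\ell(\cB'/\cB|_{V'})$. This can be done one factor of $p$ at a time. Indeed every bilinear form is $d^2Q$ for some $Q$ vanishing at $0$. As the linear phases form a divisible group, $Q$ can be adjusted so that $pQ$ lies in the group already built.

Next pass to a sublattice minimising $g(M)$. By the previous paragraph, $d^2$ is now injective on $\cP'$ and has regular image. By Lemma~\ref{lem:basic}(i), $c^*=0$ implies $c=0$. So the only quadratic phases in $(\cP')$ are those in $\cP'$. Each member of $\cN'$ is congruent modulo $(\cP')$ to a quadratic phase, which is therefore unique modulo $\cP'$. This defines a homomorphism on $\cN'/\cN$. Adjoining these phases increases $\ell(\cP')$ by at most $s$, and allows us to replace $\cN$ by $\cN'$.

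By minimality $\binom M3s\leq\binom M2(t+s)$, so $As\leq t$. Thus $d^3$ identifies $\cF_3/\cN$ with an $A$-regular group of trilinear forms modulo null forms.

\emph{Counting zeros.} Let $\sigma_k$ be the measure of the set of $x\in\Z_p^n$ with $p^k\mid F(x)$. Put $\nu=\sum_{Q\in\cP}e(Q)$. By orthogonality,
\[\sigma_k\geq p^{-\cod V-\ell(\cP)-\ell(\cF_3/\cN)}\sum_{f\in\cF_3/\cN}\E_{x\in V}\,\nu\,e(f).\]
By Lemma~\ref{lem:weyl}, and Lemma~\ref{lem:count} with $\epsilon=\eta/2$, the sum differs from $1$ by at most $2\sum_{r\geq A}p^{-\eta r/2}\leq\frac12$. Hence
\begin{equation}\label{eq:sigma}
\sigma_k\geq\tfrac12p^{-\cod V-\ell(\cP)-kR_3}.
\end{equation}

\emph{The cost is bounded.} For $2\leq m\leq2M$ consider the system in $z_1,\dotsc,z_m$ consisting of $T_2(z_\tau)$ for all pairs $\tau$ and $T_3(z_\sigma)$ for all triples $\sigma$. By Lemma~\ref{lem:subst} it is $C_2L^8/(2M)^3$-regular. If $C_2$ is large, Proposition~\ref{prop:circle}(ii) shows that its zeros modulo $p^k$ have measure $O(p^{-kR'})$, where $R'=\binom m2R_2+\binom m3R_3$.

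On the other hand, choose $z_1,\dotsc,z_m\in V$ successively, so that $\cB$ vanishes on all pairs and $d^3\cF_3$ on all triples. The conditions from $\cN$ follow from those from $\cB$. At each stage the remaining conditions define the kernel of a homomorphism. So these zeros have measure at least $p^{-kR'-g(m)}$.

It follows that $g(m)\geq-O(1)$ for $1\leq m\leq2M$, the case $m=1$ being trivial. Now $g(m)/m$ is concave in $m$ and is at most $0$ at the interior point $m=M$. So it is also bounded above on this range. Thus $g(1)$ and $g(2)$ are $O(1)$, which means that $\cod V=O(1)$ and $\ell(\cP)=kR_2+O(1)$. By \eqref{eq:sigma}, $\sigma_k\gg p^{-kR}$.

\emph{Nonsingularity.} Suppose that $F$ has no nonsingular zero over $\Q_p$. By Hensel's lemma, at every zero modulo $p^k$ all maximal minors of the Jacobian matrix $J(x)$ have valuation at least $k/2$. So $J(x)y\equiv0\pmod{p^k}$ has at least $p^{k(n-R)+k/2}$ solutions $y$. The system $(F(x),J(x)y)$ then has $\gg p^{2k(n-R)+k/2}$ zeros modulo $p^k$. But it is $(C_2L^8/2)$-regular, by Lemma~\ref{lem:subst} with the substitutions $y=0$ and $y=x$. For large $k$ this contradicts Proposition~\ref{prop:circle}(ii).\qed

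\section{Proof of Proposition~\ref{prop:descent}}\label{sec:descent}

Let $k$ be the number field. We write $h$ for the invariant over $k$ and $\bar h$ for that over $\Qb$. Implied constants are absolute. For one form and no auxiliary quadrics, linear comparisons between $h$ and $\bar h$ are known~\cite{AKZ,BL}. Relative versions with polynomial losses are in~\cite{LSZ}.

\subsection{Averaging over conjugates}

We use the standard argument for the uniqueness of a Harder--Narasimhan filtration.

\begin{lemma}\label{lem:galois}
Let $W$ be a $k$-vector space of dimension at most $n$, and let $T\subseteq W\otimes\Qb$ be a subspace of dimension $s\geq1$.
\begin{enumerate}
\item[(i)] For $0<\mu\leq1$ there is a $k$-subspace $E$ with $\dim E\leq s/\mu$, modulo which some four conjugates $T_b$ of $T$ satisfy $\sum\dim T_b-\dim\sum T_b\leq6\mu s$.
\item[(ii)] Some nonzero $k$-subspace $U$ lies in a sum of at most $2L^2(\dim U)/s$ conjugates of $T$.
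\end{enumerate}
\end{lemma}

\begin{proof}
Let $T'$ be a random conjugate of $T$. For $\Qb$-subspaces $E$ put $\psi(E)=\E\dim(E\cap T')-\mu\dim E$. We have $\psi(E+E')+\psi(E\cap E')\geq\psi(E)+\psi(E')$. So there is a unique largest maximiser $E_\mu$, and it is defined over $k$. Since $\psi(E_\mu)\geq0$, its dimension is at most $s/\mu$.

(i) If $E\supseteq E_\mu$, maximality shows that modulo $E_\mu$ the expected dimension of $E\cap T'$ is at most $\mu\dim(E/E_\mu)$. Choose the four conjugates one at a time. The overlaps total at most $\mu(s+2s+3s)$.

(ii) As a function of $\mu\in[0,1]$, $\max\psi$ falls from $s$ to $0$, with derivative $-\dim E_\mu$ almost everywhere. The range $\mu\leq1/2n$ accounts for at most $1/2$ of this fall. So $\mu\dim E_\mu\geq s/2L$ for some $\mu$. Take $U=E_\mu$. If $E\subseteq U$, maximality gives a conjugate $T'$ such that adding $U\cap T'$ to $E$ multiplies $\dim(U/E)$ by at most $1-\mu$. So $L/\mu$ conjugates suffice to cover $U$.
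\end{proof}

\subsection{Completion of the proof}

Suppose that $T\subseteq W_j\otimes\Qb$ has $\bar h(T)<A\dim T$. By Lemma~\ref{lem:galois}(ii), some nonzero $k$-subspace $U\subseteq W_j$ has $\bar h(U)<2AL^2\dim U$. It suffices to prove that
\begin{equation}\label{eq:single}
h(f)=O(\bar h(f))\qquad\text{for all }f\in W_j\text{ defined over }k.
\end{equation}
Indeed, the proof of Lemma~\ref{lem:tangent} with $\Sigma=U$ then gives $h(U)=O(AL^2\dim U)$, which is a contradiction when $C_3$ is large.

For $j=2$, \eqref{eq:single} follows by comparing both sides with the rank of $f$. So the proposition holds for quadratic systems.

Let $j=3$, and let $A_1$ be a large absolute constant. Parts (i) and (iii) of Lemma~\ref{lem:basic} hold over a field, with dimension in place of length and the same proofs. Suppose that $V$ is a $k$-subspace on which $W_2|_V$ is $A_1$-regular over $\Qb$, and that $r=\bar h(f|_V)\geq1$. We show that this invariant can be halved by passing to a $k$-subspace of codimension at most $100r$. The method, gluing several presentations of $f$, is related to that of Lampert~\cite{Lam2}.

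Apply Lemma~\ref{lem:galois}(i), with $\mu=1/100$, to a space of $r$ linear forms on $V$ which realises $\bar h(f|_V)$. Let $V'$ be the kernel of $E$. Over $\Qb$ we obtain subspaces $V_1,\dotsc,V_4$ of $V'$, each of codimension at most $r$, and linear maps $c_b:V_b\to W_2|_V$, such that $d^3f=c_b^*$ on $V_b$.

Put $H_0=\bigcap V_b$, and for $1\leq a\leq 4$ let $H_a$ be a complement to $H_0$ in $\bigcap_{b\neq a}V_b$. The sum $H_0+\dotsb+H_4$ is direct, and it has codimension at most $24\mu r$ in $V'$. By Lemma~\ref{lem:basic}(i), each $c_a-c_b$ has rank $O(r/A_1)$ on $V_a\cap V_b$. So after removing $O(r/A_1)$ dimensions from each $H_a$, all the $c_b$ defined on it agree there. They then define one linear map $c$ on the sum.

Any three of the summands lie in a common $V_b$. Hence $d^3f=c^*$ on the whole sum, and
\[\bar h(f|_{V'})\leq24\mu r+O(r/A_1)\leq r/2.\]

Starting from $V=k^n$, repeat this step until the invariant is $0$. After each step, regularise the quadratic forms over $k$ at a threshold $A_2=O(A_1L^2)$. By the quadratic case, a suitable $A_2$ restores $A_1$-regularity over $\Qb$. The quantity $\operatorname{codim}V+A_2(\dim W_2|_V-\dim W_2)$ rises by at most $200\bar h(f)$ in total. It is at least $\frac12\operatorname{codim}V$, because $W_2$ is $2A_2$-regular over $k$.

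We end with a $k$-subspace $V$ of codimension at most $400\bar h(f)$ on which $f$ lies in the ideal generated by $W_2$. This is a linear condition, so it holds over $k$. This proves \eqref{eq:single}, and with it the proposition.\qed

\begin{thebibliography}{99}

\bibitem{AKZ} K. Adiprasito, D. Kazhdan and T. Ziegler, \emph{On the Schmidt and analytic ranks for trilinear forms}, preprint, 2021.

\bibitem{BL} B. Baily and A. Lampert, \emph{Strength is bounded linearly by Birch rank}, arXiv:2410.00248.

\bibitem{Bir} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. Ser. A 265 (1962), 245--263.

\bibitem{DL} H. Davenport and D. J. Lewis, \emph{Simultaneous equations of additive type}, Philos. Trans. Roy. Soc. London Ser. A 264 (1969), 557--595.

\bibitem{D17} R. Dietmann, \emph{On the $h$-invariant of cubic forms, and systems of cubic forms}, Q. J. Math. 68 (2017), 485--501.

\bibitem{D26} R. Dietmann, \emph{Systems of cubic forms over $p$-adic fields}, arXiv:2611.39908.

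\bibitem{KLP} D. Kazhdan, A. Lampert and A. Polishchuk, \emph{Schmidt rank and singularities}, preprint, 2021.

\bibitem{Lam} A. Lampert, \emph{Slice rank and analytic rank for trilinear forms}, preprint, 2024.

\bibitem{Lam2} A. Lampert, \emph{Small ideals in polynomial rings and applications}, arXiv:2309.16847.

\bibitem{LSZ} A. Lampert, A. Snowden and T. Ziegler, \emph{Polynomial bounds for Birch's theorem}, arXiv:2512.00697.

\bibitem{LZ} A. Lampert and T. Ziegler, \emph{Relative rank and regularization}, Forum Math. Sigma 12 (2024).

\bibitem{Lov} S. Lovett, \emph{The analytic rank of tensors and its applications}, Discrete Anal. (2019), Paper No. 7.

\bibitem{Peck} L. G. Peck, \emph{Diophantine equations in algebraic number fields}, Amer. J. Math. 71 (1949), 387--402.

\bibitem{RM1} S. L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. 213 (2018), 205--235.

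\bibitem{RM2} S. L. Rydin Myerson, \emph{Systems of cubic forms in many variables}, J. Reine Angew. Math. 757 (2019), 309--328.

\bibitem{RM3} S. L. Rydin Myerson, \emph{Systems of forms in many variables}, arXiv preprint, 2017.

\bibitem{Sch} W. M. Schmidt, \emph{On cubic polynomials IV. Systems of rational equations}, Monatsh. Math. 93 (1982), 329--348.

\bibitem{Woo} T. D. Wooley, \emph{On the local solubility of Diophantine systems}, Compositio Math. 111 (1998), 149--165.

\end{thebibliography}

\end{document}
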